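\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\rob}{\mathfrak{r}_d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Finite-size corrections for the semi-discrete optimal transport of a random sample in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the speed at which the mean cost of transporting the uniform measure of the flat torus onto $n$ independent uniform points reaches its asymptotic value, in dimension $d\ge3$. For the cost $|x-y|^p$ with any $p>1$, the relative error is shown to be $O(n^{-(d-2)/d+\eps})$. This is the exponent predicted by Caracciolo, Lucibello, Parisi and Sicuro. For $p=2$ we also prove their prediction for the coefficient, which is a value of the Epstein zeta function. The proof rests on the Hessian of the cost with respect to the positions of the points.
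\end{abstract}

\section{Introduction}

The cost of transporting a measure onto a sample drawn from it is a classical object in probability \cite{AKT}, quantization \cite{DSS} and statistical physics \cite{CLPS}. In dimension $d\ge3$ and for the cost $|x-y|^p$, its mean is asymptotic to a multiple of $n^{-p/d}$. This was proved under restrictions on $p$ in \cite{DY,BB,DSS} and for all $p\geq 1$ in \cite{GT}. The role of the boundary conditions is settled in \cite{HW}.

This paper is concerned with the next term. In 2014, Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} predicted that on the flat torus the relative correction is of order $n^{-(d-2)/d}$, whatever the value of $p$, and they predicted its coefficient for $p=2$. Their formula is written for two samples. With one sample, which is the semi-discrete problem considered here, the same ansatz gives half of that coefficient. We prove the one-sample formula for $p=2$ in every dimension $d\ge3$. For every $p>1$ we prove the predicted rate as a bound on the absolute error, up to a factor $n^\eps$.

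We know of no earlier two-sided bound with this exponent, even for $p=2$. Subadditivity, as used in \cite{BB,GT}, controls the error from one side only. Linearization of the Monge--Amp\`ere equation \cite{AST,GHO} comes within a factor $\log\log n$ of the second term in dimension two \cite{GHO2}, but for $d\ge3$ the leading term is produced at the microscopic scale, where linearization fails. The recent works \cite{FM,Feng} determine the fluctuations of the quadratic cost around its mean, and \cite{GKT} bounds the moments of the displacement for general $p$.

Our starting point is the work of de Gournay, Kahn and Lebrat \cite{dGKL}. Building on \cite{KMT}, they differentiate the semi-discrete cost twice with respect to the positions of the Dirac masses, and they use the resulting matrix in a Newton method. We show that the blocks of this matrix which couple two distant regions have almost bounded trace norm, however many points the regions contain. This allows us to compare tori of different sizes without ever computing the leading term.

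\subsection{Semi-discrete optimal transport of a random sample}

For $L>0$ let $\TT_L=\RR^d/(L\ZZ)^d$. Let $\nu$ be the Lebesgue measure on $\TT_1$, let $\mu_n$ be the empirical measure of $n$ independent points of law $\nu$, and let $W_p$ be the Wasserstein distance associated with the geodesic distance. The quantity of interest is
\[
e(n)=n^{p/d}\,\EE\, W_p^p(\mu_n,\nu).
\]

It is convenient to give unit volume to each point. For an integer $N$, set $L=N^{1/d}$. Given sites $z=(z_1,\dots,z_N)\in\TT_L^N$, let $F(z)$ be the optimal cost between the Lebesgue measure of $\TT_L$ and $\sum_i\delta_{z_i}$. Then $F$ is Lipschitz, and $\EE F=Ne(N)$ when the sites are independent and uniform.

Let $c(x)=|x|^p$. For $\phi\in\RR^N$ and a lift $y\in\RR^d$ of $z_i$, set $\psi^y(x)=c(x-y)-\phi_i$ and $u=\min_y\psi^y$. Kantorovich duality reads
\begin{equation}\label{eq:dual}
F(z)=\max_{\phi}\ \int_{\TT_L}u\,dx+\sum_{i}\phi_i .
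\end{equation}
The Laguerre cell of $y$ is $\cL_y=\{x\in\RR^d:\psi^y(x)=u(x)\}$, and $\cL_i$ denotes the cell of any lift of $z_i$. When the sites are distinct, $\phi$ is a maximizer if and only if all the cells have volume $1$. Unless otherwise stated, the cells are those of a maximizer.

\subsection{Link with the Green function of the torus}

Let $G_L$ be the solution with zero mean of $-\Delta G_L=\delta_0-L^{-d}$ on $\TT_L$. It is even, it satisfies $G_L(x)=L^{2-d}G_1(x/L)$, and $|\nabla^kG_L(x)|\le C_k|x|^{2-d-k}$. Let $\Gamma$ be the fundamental solution of $-\Delta$ on $\RR^d$. The regular part of $G_1$ at the origin is classically given by
\[
\rob:=\lim_{x\to0}\big(G_1(x)-\Gamma(x)\big)=\frac{\zeta_d(1)}{4\pi^2},
\]
where $\zeta_d$ is the analytic continuation of $s\mapsto\sum_{k\in\ZZ^d\setminus\{0\}}|k|^{-2s}$.

Let $m\geq 2$ be an integer and let $v$ run through $(\frac Lm\ZZ)^d/(L\ZZ)^d$. The function $\sum_vG_L(\cdot+v)$ solves the equation that defines $G_{L/m}$, hence
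\begin{equation}\label{eq:robin}
\sum_{v\ne0}G_L(v)=\rob\big((L/m)^{2-d}-L^{2-d}\big).
\end{equation}

This identity suggests the proof. A sample of $\TT_{L/m}$ is the same thing as a periodic sample of $\TT_L$, in which each point comes with $m^d-1$ copies. We make the copies independent and follow the mean cost along the way. Its variation is expressed through the entries of the Hessian of $F$ that couple a point with its own copies, and for $p=2$ it adds up to \eqref{eq:robin}. A related idea is used in \cite{CJOX} to compute the bias due to periodization in stochastic homogenization.

\subsection{Organization of the paper}

Section~\ref{sec:hyp} fixes the notation. The result for general $p$ is Theorem~\ref{thm:p} in Section~\ref{sec:main}, and the quadratic case is Theorem~\ref{thm:2} in Section~\ref{sec:quad}. Each is accompanied by the properties of the Hessian on which it relies. The proofs occupy Sections~\ref{sec:lem} to~\ref{sec:thm}, and Section~\ref{sec:cons} gives two consequences.

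\section{Second order expansion of the mean cost}

\subsection{Hypotheses and notation}\label{sec:hyp}

Throughout, $d\ge3$ and $p>1$. We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $d$ and $p$. Balls are closed, $U^s$ is the $s$-neighborhood of a set $U$, and $\sigma$ is the $(d-1)$-dimensional Hausdorff measure.

\begin{definition}[Gen]
A configuration $z$ satisfies \textup{(Gen)} if three lifts of sites at mutual distances at most $\sqrt d\,L$ are never collinear, unless they are lifts of the same site.
\end{definition}

This condition defines an open set of full measure, and it implies that the sites are distinct. Since all the lifts of a site have the same weight, $\cL_y$ lies in the cube of side $L$ centered at $y$. Condition (Gen) therefore applies to any three cells that have a point in common.

\begin{definition}[Loc]
A configuration satisfies \textup{(Loc)} with constant $K\ge2$ if $\cL_y\subset B(y,K)$ for every $y$. In that case we write $X\preceq Y$ for $X\le CK^CY$, where $C$ depends only on $d$ and $p$.
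\end{definition}

Condition (Loc) always holds with $K=2\sqrt d\,L$. Under (Gen), $\sigma$-almost every point $x$ of $\partial\cL_y$ belongs to exactly one other cell $\cL_{y'}$, as shown in Section~\ref{sec:prop}. If $y$ and $y'$ are lifts of $z_i$ and $z_{i'}$, we set at such a point
\[
a=x-y,\qquad a'=x-y',\qquad \ell=|y-y'|,\qquad \xi=|\nabla c(a)-\nabla c(a')|.
\]
We shall use the standard inequalities
\begin{equation}\label{eq:mono}
\xi\lesssim(|a|+|a'|)^{p-2}\ell,\qquad
\big(\nabla c(a)-\nabla c(a')\big)\cdot(a-a')\gtrsim(|a|+|a'|)^{p-2}\ell^2 .
\end{equation}
They show that $\xi$ is comparable to $(|a|+|a'|)^{p-2}\ell$, and that $\{\psi^y=\psi^{y'}\}$ is a uniformly Lipschitz graph in the direction $y'-y$. Under (Loc), a ball of radius $R\ge K$ contains $\lesssim R^d$ sites, because the cells have unit volume. Consequently each cell has $\preceq1$ faces, and
\begin{equation}\label{eq:faces}
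\sigma(\partial\cL_i)\preceq1,\qquad \xi\preceq1,\qquad |\nabla c(a)|^2/\xi\preceq1/\ell .
\end{equation}
We denote by $\delta_i$ the minimum of $1$ and of the distance from $z_i$ to the other sites.

Functions on the faces that change sign when the two cells are exchanged are endowed with the scalar product
\[
\langle X,Y\rangle=\frac12\sum_i\int_{\partial\cL_i}XY\,\frac{d\sigma}{\xi}.
\]
For $h\in\RR^N$ and $b\in(\RR^d)^N$, two such functions are
\[
Dh=h_i-h_{i'},\qquad V_b=\nabla c(a)\cdot b_i-\nabla c(a')\cdot b_{i'} .
\]
Let $\Pi$ be the orthogonal projection onto the orthogonal complement of $\{Dh:h\in\RR^N\}$. Set
\[
(\sA h)_i=\int_{\partial\cL_i}Dh\,\frac{d\sigma}\xi,\qquad
\lambda_i(h)=\int_{\partial\cL_i}Dh\,\nabla c(a)\,\frac{d\sigma}\xi ,
\]
so that
\[
\cE(h,k):=\langle Dh,Dk\rangle=\sum_ik_i(\sA h)_i,\qquad \langle V_b,Dh\rangle=\sum_ib_i\cdot\lambda_i(h).
\]
We write $\cE(h)=\cE(h,h)$ and $\cE_U(h)=\sum_{z_i\in U}\int_{\partial\cL_i}(Dh)^2d\sigma/\xi$. We say that $h$ is harmonic in $U$ if $(\sA h)_i=0$ whenever $z_i\in U$. The function on $\TT_L$ that equals $h_i$ on $\cL_i$ is denoted by $\bar h$.

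Finally, two balls $U,U'$ of $\TT_L$ with the same radius $\rho$ are called \emph{separated} if their centers are at distance at least $20\rho$ and $C_0K\le\rho\le L/100$. Here $C_0$ is a large constant that depends only on $d$. The concentric balls of radius $t\rho$ are denoted by $U_t$ and $U'_t$.

\subsection{Main result}\label{sec:main}

The first proposition is the formula of \cite{dGKL} after elimination of the weights. Our periodic setting and our costs are not covered by the hypotheses of that paper, so a short proof is included.

\begin{proposition}\label{prop:hess}
Under \textup{(Gen)}, the matrices $H_{jl}=\nabla_{z_l}\nabla_{z_j}F$ exist for $j\ne l$. If $b$ and $b'$ have disjoint supports, then
\begin{equation}\label{eq:hess}
b'\cdot Hb=-\langle V_{b'},\Pi V_b\rangle .
\end{equation}
Under \textup{(Loc)}, $|H_{jl}|\preceq\delta_j^{-1}+\delta_l^{-1}$. Moreover $H_{jl}$ is integrable, and it is the mixed derivative of $F$ in the sense of distributions on $\TT_L^N$.
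\end{proposition}

The key estimate concerns the block $H_{U,U'}=(H_{jl})_{z_j\in U,\,z_l\in U'}$. We denote by $\|\cdot\|_1$ the trace norm, which is the sum of the singular values.

\begin{proposition}\label{prop:trace}
Under \textup{(Gen)} and \textup{(Loc)}, if $U$ and $U'$ are separated, then $\|H_{U,U'}\|_1\preceq1$.
\end{proposition}

It leads to the following rate of convergence.

\begin{theorem}\label{thm:p}
Let $d\ge3$ and $p>1$. The sequence $e(n)$ has a limit $\beta_{p,d}\in(0,\infty)$, and for every $\eps>0$ there is a constant $C_\eps$ such that, for all $n$,
\[
\big|\,n^{p/d}\,\EE\,W_p^p(\mu_n,\nu)-\beta_{p,d}\,\big|\le C_\eps\,n^{-\frac{d-2}{d}+\eps}.
\]
\end{theorem}

\subsection{The quadratic case}\label{sec:quad}

When $p=2$ the distant blocks of the Hessian can be identified. The notation $\|\cdot\|_{\rm op}$ stands for the operator norm.

\begin{proposition}\label{prop:homog}
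Let $p=2$ and $H^0_{jl}=-2\nabla^2G_L(z_j-z_l)$. Under \textup{(Gen)} and \textup{(Loc)}, if $U$ and $U'$ are separated with radius $\rho$, then
\[
\|H_{U,U'}-H^0_{U,U'}\|_{\rm op}\preceq\rho^{-\frac1{d+2}}
\quad\text{and}\quad
\sum_{z_j\in U,\ z_l\in U'}\Big|\tr H_{jl}+\frac2N\Big|^2\preceq\rho^{-\frac1{d+2}} .
\]
\end{proposition}

\begin{theorem}\label{thm:2}
Let $d\ge3$. For every $\theta<\frac1{2d(d-1)(d+2)}$,
\[
\EE\,W_2^2(\mu_n,\nu)=\frac{\beta_{2,d}}{n^{2/d}}+\frac{\zeta_d(1)}{4\pi^2\,n}+O(n^{-1-\theta}).
\]
\end{theorem}

\subsection{Technical lemmata}\label{sec:lem}

Three lemmata are needed. The first provides (Loc) with a small constant. The second gives elliptic estimates for $\sA$ whose constants do not deteriorate when two sites are very close. The third compares $\sA$ with the Laplacian when $p=2$.

\subsubsection{Size of the cells}

The next lemma is a soft form of the large-scale regularity theory developed in \cite{GHO,Koch,GKT}, and its first step goes back to \cite{BJR}. We claim no novelty for it, and we prove the version that we need.

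\begin{lemma}\label{lem:loc}
Suppose that the sites are distinct, and that some coupling between the Lebesgue measure and $\sum_i\delta_{z_i}$ moves no point by more than $W\ge1$. Then for every $\eps>0$, \textup{(Loc)} holds with $K=C_\eps WL^\eps$, where $C_\eps$ depends only on $d,p,\eps$.
\end{lemma}

\begin{proof}
Set $a(x)=x-y$ for $x\in\cL_y$, so that $\nabla u=\nabla c(a)$ almost everywhere. Let $K_0=\max\{|x-y|:x\in\cL_y\}$, and let $E(R)$ be the supremum of the averages of $|a|^p$ over the balls of radius $R$ in $\RR^d$. Optimality gives $E(L)\lesssim W^p$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:sup}
E(R)\le D^p\quad\Longrightarrow\quad K_0\lesssim\max\big(D,\ D^{\frac p{p+d}}R^{\frac d{p+d}}\big).
\end{equation}
Take $x\in\cL_y$ with $|x-y|=K_0$, and fix $c_0>0$ such that $2(\frac12+2c_0)^p<1$. If $x'\in\cL_{y'}$, then
\[
c(x-y)+c(x'-y')\le c(x-y')+c(x'-y).
\]
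When $x'$ is within $c_0K_0$ of $\frac{x+y}2$, this inequality forces $|x'-y'|>c_0K_0$. Thus $|a|\ge c_0K_0$ on a ball of radius $c_0K_0$, and \eqref{eq:sup} follows.

\emph{Step 2.} We claim that there is a constant $C_1=C_1(d,p)$ with the following property: for every $\vartheta\in(0,\frac14)$ there is $\eta\in(0,1)$ such that
\begin{equation}\label{eq:step}
E(R)\le D^p,\quad W\le\eta D,\quad D\le\eta R\qquad\Longrightarrow\qquad E(\vartheta R)\le C_1D^p .
\end{equation}
Consider a sequence of data such that $E(R)\le D^p$, $W/D\to0$ and $t:=D/R\to0$, together with a ball of radius $\vartheta R$, which we may center at $0$. Set
\[
\hat a(x)=\frac{a(Rx)}D,\qquad \hat u(x)=\frac{u(Rx)}{RD^{p-1}},\qquad T(x)=x-t\hat a(x),
\]
where the additive constant in $\phi$ is chosen so that $\hat u$ has zero mean on the unit ball $B_1$. Since $\nabla\hat u=\nabla c(\hat a)$, we may assume that $\hat a\rightharpoonup a_\infty$ in $L^p(B_1)$, and that $\hat u\to u_\infty$ weakly in $W^{1,p'}(B_1)$ and strongly in $L^{p'}(B_1)$, where $p'=p/(p-1)$. By \eqref{eq:sup}, $T$ tends uniformly to the identity. By hypothesis, there is a coupling $\pi(dx,dy)$ between the Lebesgue measure and its image under $T$ on which $|x-y|\le W/R=o(t)$.

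Let $0\le\chi\in C_c^\infty(B_1)$. Then $(\chi\circ T-\chi)/t\rightharpoonup-\nabla\chi\cdot a_\infty$ in $L^p$, while
\[
\int(\chi\circ T-\chi)\,dx=\int(\chi(y)-\chi(x))\,d\pi=o(t).
\]
Hence $\operatorname{div}a_\infty=0$ in $B_1$.

For a rescaled site $y$, the function $x\mapsto\hat u(x)/t-c((x-y)/t)$ attains its maximum at every point of the cell of $y$. For every smooth compactly supported field $b$ it follows that
\[
\int\chi\circ T\,\Big[\frac{\hat u}t-c(\hat a)\Big]dx\ \ge\
\int\chi(y)\Big[\frac{\hat u(x+tb(x))}t-c\Big(b(x)+\frac{x-y}t\Big)\Big]d\pi .
\]
The right-hand side equals $t^{-1}\int\chi\hat u+\int\chi\,(b\cdot\nabla u_\infty-c(b))+o(1)$. Moreover,
\[
\frac1t\int(\chi\circ T-\chi)\,\hat u\ \longrightarrow\ -\int u_\infty\nabla\chi\cdot a_\infty=\int\chi\,a_\infty\cdot\nabla u_\infty .
\]
Let $c^*$ be the Legendre transform of $c$. Optimizing in $b$, we obtain
\[
\limsup\int\chi\,c(\hat a)\le\int\chi\,\big(a_\infty\cdot\nabla u_\infty-c^*(\nabla u_\infty)\big)\le\int\chi\,c(a_\infty).
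\]
By weak lower semicontinuity, both inequalities are equalities. Therefore $a_\infty=\nabla c^*(\nabla u_\infty)$, and $u_\infty$ is $p'$-harmonic in $B_1$. The interior estimate $\sup_{B_{1/2}}|\nabla u_\infty|\lesssim\|\nabla u_\infty\|_{L^{p'}(B_1)}$ for such functions \cite{DiB,Tol} gives $|a_\infty|\lesssim1$ on $B_{1/2}$. Now choose $\chi$ between the indicators of $B_\vartheta$ and $B_{2\vartheta}$. The upper limit of the averages of $|\hat a|^p$ on $B_\vartheta$ is then bounded by a constant independent of $\vartheta$. This proves \eqref{eq:step} by contradiction.

\emph{Step 3.} Choose $\vartheta$ such that $\vartheta^{-\eps p}\ge C_1$. Set $R_k=\vartheta^kL$ and $D_k=\vartheta^{-\eps k}D_0$, where $D_0=CW/\eta$ and $C\geq1$ is large enough for $E(L)\le D_0^p$. By \eqref{eq:step}, $E(R_k)\le D_k^p$ up to and including the first index $k$ such that $D_k>\eta R_k$. For this index \eqref{eq:sup} gives $K_0\lesssim D_k/\eta$. Finally $R_k\ge\vartheta$, so that $D_k=D_0(L/R_k)^\eps\le D_0(L/\vartheta)^\eps$.
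\end{proof}

\subsubsection{Estimates on the tessellation}

In this section (Gen) and (Loc) hold, with $K\le L/100$.

\begin{lemma}\label{lem:graph}
For all $h\in\RR^N$, all measurable $U\subset\TT_L$, all $w\in\RR^d$ and all $s\ge10K$,
\begin{align}
\int_U|\bar h(x+w)-\bar h(x)|^2dx&\preceq(1+|w|)^2\,\cE_{U^{|w|+4K}}(h),\label{eq:poin}\\
\cE_U(h)&\preceq\sum_{z_i\in U^s}\Big(\frac{h_i^2}{s^2}+|h_i|\,|(\sA h)_i|\Big),\label{eq:cacc}\\
\sum_{z_i\in U}|\lambda_i(h)|^2&\preceq\cE_{U^1}(h)+\sum_{z_i\in U^1}|(\sA h)_i|^2.\label{eq:flux}
\end{align}
\end{lemma}

\begin{proof}
Let $|w|\le1$. The cells that contain $x$ and $x+w$ have unit volume and lie in $B=B(x,3K)$. The $L^1$ Poincar\'e inequality in $B$, the Cauchy--Schwarz inequality and \eqref{eq:faces} give
\[
|\bar h(x+w)-\bar h(x)|\lesssim K\sum_i\int_{\partial\cL_i\cap B}|Dh|\,d\sigma\preceq\cE_{B(x,4K)}(h)^{1/2}.
\]
Squaring and integrating proves \eqref{eq:poin} in this case. A general $w$ is split into $\lceil|w|\rceil$ equal steps.

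For the other two estimates, link two sites when their distance is less than $c_1K^{-d}$, and call \emph{clusters} the connected components. A ball of radius $K$ contains $\lesssim K^d$ sites, so the clusters have diameter less than $1$ if $c_1$ is small. Write $(\sA h)_i=\sum_{i'}\omega_{ii'}(h_i-h_{i'})$, where $\omega_{ii'}$ is the integral of $1/\xi$ on the common face. By \eqref{eq:mono},
\begin{equation}\label{eq:long}
\omega_{ii'}\preceq1\quad\text{if $z_i$ and $z_{i'}$ belong to different clusters.}
\end{equation}

Take a function $\chi$ with values in $[0,1]$ and Lipschitz constant $\lesssim1/s$, equal to $1$ on $U^{s/3}$ and to $0$ outside $U^{2s/3}$. Fix one site in each cluster, and let $\chi_i$ be the value of $\chi$ at the chosen site of the cluster of $z_i$. Then $D\chi$ vanishes inside the clusters, and $|D\chi|\preceq1/s$ elsewhere. Estimate \eqref{eq:cacc} follows from \eqref{eq:long} and from
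\[
\cE_U(h)\le2\cE(\chi h)=2\sum_i\chi_i^2h_i(\sA h)_i+\sum_{i,i'}\omega_{ii'}h_ih_{i'}(\chi_i-\chi_{i'})^2 .
\]

Now fix $j$, let $\mathcal C$ be its cluster, and set
\[
X=\sum_{i\in\mathcal C,\ i'\notin\mathcal C}\omega_{ii'}|h_i-h_{i'}|+\sum_{i\in\mathcal C}|(\sA h)_i| .
\]
Sum $(\sA h)_i$ over $S=\{i\in\mathcal C:h_i\ge h_j\}$. The terms internal to $S$ cancel, and the terms from $S$ to $\mathcal C\setminus S$ are nonnegative. Hence $\sum_{i'\in\mathcal C}\omega_{ji'}(h_j-h_{i'})_+\le X$. The same holds for $-h$, so that $\sum_{i'}\omega_{ji'}|h_j-h_{i'}|\le3X$ and $|\lambda_j(h)|\preceq X$. By \eqref{eq:long},
\[
X^2\preceq\cE_{B(z_j,1)}(h)+\sum_{|z_i-z_j|\le1}|(\sA h)_i|^2 .
\]
Summing over $j$ gives \eqref{eq:flux}.
\end{proof}

The last lemma is the usual consistency property of two-point finite volume schemes \cite{EGH}. A function $f$ is identified with the vector $(f(z_i))_i$, and we set $m_i(f)=\sup_{B(z_i,2K)}|\nabla^2f|$.

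\begin{lemma}\label{lem:cons}
Let $p=2$ and $f\in C^2(\TT_L)$. Then $|(\sA f)_i|\preceq m_i(f)$, and for all $k\in\RR^N$,
\begin{equation}\label{eq:weak}
\Big|\cE(f,k)+\frac12\int\bar k\,\Delta f\Big|^2\preceq\cE(k)\sum_im_i(f)^2 .
\end{equation}
If $h$ is harmonic in $U^1$, then
\begin{equation}\label{eq:grad}
\sum_{z_j\in U}|\lambda_j(h)+\nabla f(z_j)|^2\preceq\cE_{U^1}(h-f)+\sum_{z_i\in U^1}m_i(f)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Here $\xi=2\ell$, and the outer normal to $\cL_y$ is $\mathbf n=(y'-y)/\ell$. On $\partial\cL_i$ we therefore have
\[
Df/\xi=-\tfrac12\nabla f(x)\cdot\mathbf n+O(Km_i(f)).
\]
The divergence theorem in each cell and \eqref{eq:faces} give the bound on $(\sA f)_i$ and, with the Cauchy--Schwarz inequality, estimate \eqref{eq:weak}. Since $\nabla c(a)=2a$ and $\int_{\partial\cL_i}a\otimes\mathbf n\,d\sigma$ is the identity matrix, they also give $|\lambda_i(f)+\nabla f(z_i)|\preceq m_i(f)$. Applying \eqref{eq:flux} to $h-f$ proves \eqref{eq:grad}.
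\end{proof}

\subsection{Proof of the propositions}\label{sec:prop}

\begin{proof}[Proof of Proposition~\ref{prop:hess}]
We first check that the points common to three cells $\cL_y,\cL_{y'},\cL_{y''}$ form a $\sigma$-null set. If $y,y',y''$ are lifts of one site, these points lie in two distinct hyperplanes. Otherwise $y,y',y''$ span a plane $P$, by (Gen). For $x\notin P$ the vectors $\nabla c(x-y)$, $\nabla c(x-y')$ and $\nabla c(x-y'')$ are linearly independent, so outside $P$ the set $\{\psi^y=\psi^{y'}=\psi^{y''}\}$ is a $C^1$ manifold of codimension two. Inside $P$ it meets each line parallel to $y'-y$ at most once, by \eqref{eq:mono}. Since $d\ge3$, the claim follows.

Now let $\tau=(z,\phi)$ vary freely near a point $\tau_0$ that satisfies (Gen). The cell $\cL_y$ is defined by finitely many inequalities $f_k\le0$, where $f_k=\psi^y-\psi^{y_k}$ is $C^1$ in $(x,\tau)$. We claim that, for every continuous function $g$, the integral $\int_{\cL_y}g$ is $C^1$ in $\tau$, and that its derivative in the direction $(b,\dot\phi)$ is
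\begin{equation}\label{eq:var}
\int_{\partial\cL_y}g\,(V_b+D\dot\phi)\,\frac{d\sigma}\xi .
\end{equation}
To see this, replace the indicator of $\cL_y$ by $\prod_k\chi(f_k/\eta)$, where $\chi$ is a smooth step function, and differentiate in $\tau$. In the $k$-th term, use $f_k$ as a coordinate in the direction $y_k-y$, which \eqref{eq:mono} allows. Since triple points are negligible, dominated convergence shows that the derivative tends to \eqref{eq:var} as $(\eta,\tau)\to(0,\tau_0)$. This holds at every $\tau_0$ satisfying (Gen), so the convergence is locally uniform and the limit is continuous, which proves the claim.

With $g=1$, we find that the Hessian in $\phi$ of the concave function in \eqref{eq:dual} is $-\sA$. If $\cE(h)=0$ at a maximizer, then $\bar h$ has zero total variation, so $h$ is constant. The maximizer is thus unique up to a constant, and it is $C^1$ in $z$ by the implicit function theorem. The volumes of the cells stay equal to $1$, which by \eqref{eq:var} means that $V_b+D\dot\phi$ is orthogonal to every $Dh$. In other words, $V_b+D\dot\phi=\Pi V_b$.

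Differentiating \eqref{eq:dual} gives $\nabla_{z_j}F=-\int_{\cL_j}\nabla c(x-z_j)\,dx$. If $b_j=0$, formula \eqref{eq:var} applies to this integral and yields \eqref{eq:hess}. If $b$ is a unit vector supported at the index $j$, then $\langle V_b,V_b\rangle\preceq1/\delta_j$ by \eqref{eq:faces}. The bound on $H_{jl}$ follows, and with $K=2\sqrt d\,L$ it shows that $H_{jl}$ is integrable.

Finally, for almost every choice of the other sites, the positions $z_l$ that violate (Gen) lie in finitely many segments. Almost every line parallel to a given axis avoids these segments, so $\nabla_{z_j}F$ is $C^1$ along it. Hence $H_{jl}$ is also the weak derivative.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
Let $b$ be supported on the sites of $U'$, with Euclidean norm $|b|$. Define $h=h^b$ by $\sum_ih_i=0$ and
\[
\cE(h,k)=\sum_lb_l\cdot\lambda_l(k)\qquad\text{for all }k\in\RR^N .
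\]
Then $\Pi V_b=V_b-Dh$, and $h$ is harmonic outside $U'_2$. No face touches both a cell of $U$ and a cell of $U'$, so \eqref{eq:hess} becomes
\begin{equation}\label{eq:repr}
(Hb)_j=\lambda_j(h)\qquad\text{for }z_j\in U .
\end{equation}

We first prove that
\begin{equation}\label{eq:energy}
\cE_{U_9}(h)\preceq|b|^2 .
\end{equation}
Work modulo constants, with the scalar product $\cE$. Let $\mathcal H$ be the space of vectors that are harmonic in $U'_2$. Its orthogonal complement consists of the vectors supported on the sites of $U'_2$. Let $g$ be the projection of $h$ onto $\mathcal H$. By \eqref{eq:flux},
\[
\cE(g)=\cE(h,g)=\sum_lb_l\cdot\lambda_l(g)\preceq|b|\,\cE(g)^{1/2}.
\]
Since $h-g$ is constant outside $U'_2$, this proves \eqref{eq:energy}. Together with \eqref{eq:repr} and \eqref{eq:flux}, it gives $\|H_{U,U'}\|_{\rm op}\preceq1$.

To bound the other singular values we iterate the Caccioppoli and Poincar\'e inequalities, as in \cite{BH}. Let $1\le r\le c_2\rho$, where $c_2=c_2(d)$ is small, and cover $U_5$ with $\lesssim(\rho/r)^d$ cubes of a grid of side $r$. Suppose that $\bar h$ has zero mean on each of these cubes. This restricts $b$ to a subspace of codimension $\lesssim(\rho/r)^d$. On each such cube $Q$,
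\[
\int_Q\bar h^2\le r^{-d}\int_{|w|\le\sqrt d\,r}\int_Q|\bar h(x+w)-\bar h(x)|^2\,dx\,dw .
\]
For $2\le t\le4$, estimate \eqref{eq:cacc} with $s=\rho/(4d)$, followed by \eqref{eq:poin}, then gives
\[
\cE_{U_t}(h)\preceq\rho^{-2}\int_{U_{t+1/(2d)}}\bar h^2\preceq(r/\rho)^2\,\cE_{U_{t+1/d}}(h).
\]
After $2d$ iterations, \eqref{eq:energy}, \eqref{eq:flux} and \eqref{eq:repr} show that $|H_{U,U'}b|\preceq(r/\rho)^{2d}|b|$ on that subspace. The matrix $H_{U,U'}$ has $\lesssim\rho^d$ columns. By the min-max principle, its $k$-th singular value is therefore $\preceq k^{-2}$ for every $k$, and these bounds are summable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:homog}]
We keep the notation of the previous proof, with $|b|=1$. Let
\[
f(x)=2\sum_lb_l\cdot\nabla G_L(x-z_l),
\]
so that $(H^0b)_j=-\nabla f(z_j)$. In $U_9$ the function $f$ satisfies $\Delta f=0$ and $|\nabla^kf|\lesssim\rho^{1-k-d/2}$ for $k\leq 2$. Its values elsewhere play no role in the estimates below, so Lemma~\ref{lem:cons} applies to it.

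We first compare local averages of $\bar h$ and $f$. Let $r=\rho^{d/(d+2)}$, and let $\eta_r$ be a smooth radial mollifier supported in $B(0,r)$. For $x,x'\in U_4$, set
\[
g=\eta_r(\cdot-x)-\eta_r(\cdot-x'),\qquad f^g=2G_L*g ,
\]
and let $k^g$ solve $\cE(k^g,k)=\int g\bar k$ for all $k$. We have $-\frac12\Delta f^g=g$ and
\[
|\nabla^2f^g(y)|\lesssim(r+|y-x|)^{-d}+(r+|y-x'|)^{-d},
\]
whence $\sum_im_i(f^g)^2\preceq r^{-d}$. By \eqref{eq:weak}, $\cE(k^g-f^g)\preceq r^{-d}$. Now $k^g$ is harmonic in $U'_2$, and
\[
\int g\bar h=\cE(k^g,h)=\sum_lb_l\cdot\lambda_l(k^g),\qquad \int gf=-\sum_lb_l\cdot\nabla f^g(z_l).
\]
Estimate \eqref{eq:grad} in $U'$ thus gives $|\int g(\bar h-f)|\preceq r^{-d/2}$. In other words, the oscillation of $(\bar h-f)*\eta_r$ on $U_4$ is $\preceq r^{-d/2}$.

On $U_4$ we have $f*\eta_r=f$, and $\|\bar h-\bar h*\eta_r\|_{L^2(U_4)}\preceq r$ by \eqref{eq:poin} and \eqref{eq:energy}. On each cell inside $U_4$, $f$ varies by $\lesssim K\rho^{-d/2}$. There is consequently a constant $c_3$ such that the vector $k=h-f-c_3$ satisfies
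\[
\sum_{z_i\in U_3}k_i^2\preceq r^2+(\rho/r)^d=2\rho^{\frac{2d}{d+2}},\qquad
\sum_{z_i\in U_3}|(\sA k)_i|^2\preceq\sum_{z_i\in U_3}m_i(f)^2\lesssim\rho^{-2}.
\]
By \eqref{eq:cacc}, $\cE_{U_2}(h-f)\preceq\rho^{-2/(d+2)}$. Then \eqref{eq:repr} and \eqref{eq:grad} give the bound on the operator norm.

Away from the origin $\Delta G_L=1/N$, so $\tr H^0_{jl}=-2/N$. The matrix $Y$ with entries $\tr H_{jl}+2/N$ is thus a sum of $d$ submatrices of $H_{U,U'}-H^0_{U,U'}$, and $\|Y\|_{\rm op}\preceq\rho^{-1/(d+2)}$. It is also the sum of $d$ submatrices of $H_{U,U'}$ and of a matrix of rank one and norm $\lesssim\rho^d/N$, so $\|Y\|_1\preceq1$ by Proposition~\ref{prop:trace}. We conclude with the inequality $\sum_{j,l}|Y_{jl}|^2\le\|Y\|_{\rm op}\|Y\|_1$.
\end{proof}

\subsection{Proof of the theorems}\label{sec:thm}

Fix $m\in\{2,3\}$ and $\gamma\in(0,1)$, and let $n$ be large. Set
\[
M=m^d,\qquad N=Mn,\qquad L=N^{1/d},\qquad r=L^{1-\gamma},\qquad G=G_L .
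\]
We write $X=O^*(Y)$ if $|X|\le C_\eps L^\eps Y$ for every $\eps>0$, where $C_\eps$ may also depend on $d,p,\gamma$. To treat both theorems at once, let $(\kappa,\alpha)=(2,\frac1{2d+4})$ if $p=2$ and $(\kappa,\alpha)=(0,0)$ otherwise, and set $Y_{jl}=\tr H_{jl}+\kappa/N$.

\subsubsection{Construction of the interpolation}

Let $v_1,\dots,v_M$ be the points of $(\frac Lm\ZZ)^d/(L\ZZ)^d$. Their mutual distances are at least $L/3$. Let $x_1,\dots,x_n$ be uniform in $\TT_L$ and let $g_{i,s}$ be standard Gaussian vectors, all independent. The $N$ sites are indexed by pairs $(i,s)$ with $i\le n$ and $s\le M$. For a given $t\in[0,r^2]$, a site is said to be \emph{attached} to $x_i$ if
\[
z_{i,s}=x_i+v_s+\sqrt{2t}\,g_{i,s},
\]
and it is said to be \emph{free} if it is uniform and independent of everything else.

If $t=0$ and all the sites are attached, the configuration is periodic. Lifting and projecting transport plans shows that its cost is $M$ times that of its projection on $\TT_{L/m}$, so $\EE F=Ne(n)$. If all the sites with $s\ge2$ are free, the $N$ sites are independent and uniform, so $\EE F=Ne(N)$. We pass from the first model to the second by increasing $t$ up to $r^2$, and then freeing the sites one at a time.

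In each intermediate model with $t>0$, condition (Gen) holds almost surely. Moreover, for fixed $s$ the layer $(z_{i,s})_{i\le n}$ is an independent uniform sample. We use the following result \cite{SY,GTS}: for $d\ge3$ and every $A>0$, with probability $1-O(n^{-A})$, the uniform measure on the unit cube can be transported onto a sample of size $n$ without moving any point by more than $C_A(\log n/n)^{1/d}$.

Let $\cG$ be the event on which every layer can be reached from the uniform measure of mass $n$ on $\TT_L$ by moves of length at most $\log n$, and $\sqrt2\,|g_{i,s}|\le\log n$ for all attached sites. Its complement has probability $O(n^{-A})$ for every $A$. By Lemma~\ref{lem:loc}, on $\cG$ condition (Loc) holds with a deterministic constant $K=O^*(1)$.

The complement of $\cG$ is negligible in all that follows. Indeed, Proposition~\ref{prop:hess} always gives $|H_{jl}|\lesssim L^C(\delta_j^{-1}+\delta_l^{-1})$. On the unit ball, the difference of two sites has a density bounded uniformly in $t$, so $\EE\,\delta_j^{-2}\lesssim N$ because $d\ge3$. By the Cauchy--Schwarz inequality,
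\begin{equation}\label{eq:bad}
\EE\big[|Y_{jl}|+|H_{jl}|\,;\ \cG^c\big]=O(n^{-A})\qquad\text{for every }A,
\end{equation}
uniformly over the intermediate models.

\subsubsection{Blurring the copies}

Suppose that all the sites are attached, and that $t>0$. The density $\varrho_t$ of $(z_{i,1},\dots,z_{i,M})$ is smooth and solves $\partial_t\varrho_t=\sum_s\Delta_s\varrho_t$. It is invariant under simultaneous translations, that is, $\sum_s\nabla_s\varrho_t=0$. Hence $\partial_t\varrho_t=-\sum_{s\ne s'}\nabla_s\cdot\nabla_{s'}\varrho_t$, and Proposition~\ref{prop:hess} gives
\[
\frac d{dt}\EE F=-\sum_{s\ne s'}\EE\sum_{i\le n}\tr H_{(i,s),(i,s')} .
\]
On $\cG$, the sites $z_{i,s}$ and $z_{i,s'}$ are at distance at least $L/4$. The pairs of points at such a distance are covered by $\lesssim1$ products $U\times U'$ of separated balls of radius $L/100$. Since $(i,s)\mapsto(i,s')$ is injective,
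\[
\sum_{i\,:\,z_{i,s}\in U,\ z_{i,s'}\in U'}\big|\tr H_{(i,s),(i,s')}\big|\le\|H_{U,U'}\|_1\preceq1 .
\]
Thus $\frac d{dt}\EE F=O^*(1)$. As $\EE F$ is continuous at $t=0$, it changes by $O^*(r^2)$ when $t$ goes from $0$ to $r^2$.

\subsubsection{Freeing the copies}

From now on $t=r^2$. For $k=M,\dots,2$, and for each $k$ successively for $i=1,\dots,n$, we free the site $l=(i,k)$. Let $J_{i,k}$ be the mean cost before this step minus the mean cost after it. Expectations below refer to the model after the step.

Let $P_\tau$ be the heat kernel of $\TT_L$, and set
\[
\Psi=G*P_{r^2}=\int_{r^2}^\infty(P_\tau-1/N)\,d\tau=G-\int_0^{r^2}(P_\tau-1/N)\,d\tau .
\]
Then $\Psi$ has zero mean and $-\Delta\Psi=P_{r^2}-1/N$. The Gaussian bounds on $P_\tau$ give $|\Psi|\lesssim r^{2-d}$ everywhere, and
\begin{equation}\label{eq:psi}
|\nabla\Psi(x)|\lesssim L^{1-d},\qquad|\Psi(x)-G(x)|\lesssim r^2L^{-d}\qquad\text{for }|x|\ge L/10 .
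\end{equation}

Let $\Phi(x,z)=\EE[F\mid x_i=x,\ z_l=z]$. Before the step, the conditional density of $z_l$ was $P_{r^2}(z-x-v_k)$. Since $-\Delta\Psi(z-x-v_k)=\nabla_x\cdot\nabla_z[\Psi(z-x-v_k)]$, two integrations by parts give
\begin{align*}
J_{i,k}&=-\frac1N\iint\Delta\Psi(z-x-v_k)\,\Phi(x,z)\,dx\,dz\\
&=N\sum_{s<k}\EE\big[\Psi(z_l-x_i-v_k)\,\tr H_{(i,s),l}\big].
\end{align*}
Fix $s<k$ and write $j=(i,s)$. Integrating in $z_l$ shows that $\EE\tr H_{jl}=0$. We may therefore replace the weight by
\[
w=\Psi(z_l-x_i-v_k)-\Psi(v_s-v_k),
\]
which is small when $z_l$ is close to $z_j$. As $\EE w=-\Psi(v_s-v_k)$, the term of index $s$ equals
\begin{equation}\label{eq:term}
N\,\EE[w\tr H_{jl}]=\kappa\,\Psi(v_s-v_k)+N\,\EE[wY_{jl}] .
\end{equation}
It remains to bound $N\,\EE[wY_{jl}]$. We always have $|w|\lesssim r^{2-d}$. On $\cG$, estimate \eqref{eq:psi} gives
\begin{equation}\label{eq:w}
|w|\lesssim\big(|z_j-z_l|+r\log n\big)L^{1-d}\qquad\text{if }|z_j-z_l|\le L/10 .
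\end{equation}

\emph{Distant sites.} Let $\rho_0=100\sqrt d\,C_0K$ and $\rho=2^q\rho_0$, where $q\ge0$ is an integer. Let $I_\rho$ be the event $\cG\cap\{\rho<|z_j-z_l|\le2\rho\}$, which is empty unless $\rho<\sqrt d\,L/2$. The pairs of points whose distance lies in $(\rho,2\rho]$ are covered by $\lesssim(L/\rho)^d$ products of separated balls of radius $\rho/(100\sqrt d)$. By Proposition~\ref{prop:trace}, or by Proposition~\ref{prop:homog} if $p=2$, we have on $\cG$
\[
\sum_{\rho<|z_{j'}-z_{l'}|\le2\rho}|Y_{j'l'}|^2\preceq(L/\rho)^d\rho^{-2\alpha}.
\]
The free sites $z_{1,k},\dots,z_{i,k}$ can be permuted without changing the law of the configuration or the event $\cG$. Independently, so can the $i$ groups $(x_{i'},z_{i',1},\dots,z_{i',k-1})$, $i'\le i$. The pair $(j,l)$ thus plays the same role as each of the $i^2$ pairs $((i',s),(i'',k))$ with $i',i''\le i$, and
\[
\EE\big[|Y_{jl}|^2;I_\rho\big]\preceq i^{-2}(L/\rho)^d\rho^{-2\alpha}.
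\]
Since $z_j$ and $z_l$ are independent and uniform, $I_\rho$ has probability $\lesssim(\rho/L)^d$. By the Cauchy--Schwarz inequality, $\EE[|Y_{jl}|;I_\rho]\preceq\rho^{-\alpha}/i$. We combine this with \eqref{eq:w} when $2\rho\le L/10$, and with $|w|\lesssim r^{2-d}$ otherwise. There are $O(\log L)$ values of $\rho$, so
\begin{equation}\label{eq:far}
N\sum_\rho\EE\big[|wY_{jl}|;I_\rho\big]=\frac1i\,O^*\big(Lr+L^{2-\alpha}(L/r)^{d-2}\big).
\end{equation}

\emph{Close sites.} Let $I=\cG\cap\{|z_j-z_l|\le\rho_0\}$. On this event $|Y_{jl}|\preceq\delta_j^{-1}+\delta_l^{-1}$, and
\[
\delta_j^{-1}\le1+\sum_{j'\ne j}|z_{j'}-z_j|^{-1}\mathbf 1_{\{|z_{j'}-z_j|\le1\}},
\]
with a similar bound for $\delta_l^{-1}$. On $\cG$, a site $j'\notin\{j,l\}$ that lies within $\rho_0+1$ of $z_j$ is not attached to $x_i$. For the sites $j'\neq l$ that are not attached to $x_i$, the points $z_j,z_l,z_{j'}$ are independent and uniform, so each contributes $\lesssim\rho_0^d/N^2$ to $\EE[\delta_j^{-1}+\delta_l^{-1};I]$. The remaining terms contribute $\lesssim\rho_0^d/N$. Hence $\EE[|Y_{jl}|;I]\preceq1/N$, and by \eqref{eq:w},
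\begin{equation}\label{eq:near}
N\,\EE\big[|wY_{jl}|;I\big]=O^*(rL^{1-d}).
\end{equation}

\subsubsection{Summation over the scales}

We sum \eqref{eq:term} over $i$ and over $s<k$, using \eqref{eq:bad}, \eqref{eq:far} and \eqref{eq:near}. We then replace $\Psi$ by $G$ with the help of \eqref{eq:psi}, and we add the error $O^*(r^2)$ due to blurring. This gives
\[
N\big(e(n)-e(N)\big)=\kappa\,n\sum_{s<k}G(v_s-v_k)+O^*\big(Lr+L^{2-\alpha}(L/r)^{d-2}\big).
\]
The sum over $s<k$ equals $\frac M2\sum_{v\ne0}G(v)$, and \eqref{eq:robin} evaluates it. Setting
\[
\tilde e(n)=e(n)-\tfrac\kappa2\,\rob\,n^{-\frac{d-2}d},
\]
we obtain
\[
\tilde e(n)-\tilde e(m^dn)=L^{2-d}\,O^*\big(L^{-\gamma}+L^{-\alpha+(d-2)\gamma}\big).
\]
If $p\ne2$ we take $\gamma$ arbitrarily small, and if $p=2$ we take $\gamma=\alpha/(d-1)$. We conclude that
\begin{equation}\label{eq:cauchy}
|\tilde e(n)-\tilde e(m^dn)|\le Cn^{-\varsigma},\qquad m\in\{2,3\},
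\end{equation}
for every positive $\varsigma<\frac{d-2}d$ in general, and for every positive $\varsigma<\frac{d-2}d+\frac1{2d(d-1)(d+2)}$ if $p=2$.

It remains to check that $e(n)$ converges along all the integers. Summing \eqref{eq:cauchy}, we find a sequence $\eps_n\to0$ such that $|e(2^{dq}n)-e(n)|$ and $|e(3^{dq}n)-e(n)|$ are at most $\eps_n$ for all $q\ge0$. The measure $\mu_{n+1}$ is the average of the $n+1$ empirical measures obtained by leaving out one point. By convexity of $W_p^p$, the sequence $n^{-p/d}e(n)$ is therefore nonincreasing. Given $n$, $n'$ and $\eta>0$, the irrationality of $\log2/\log3$ provides integers $q,q'\geq 0$ such that $1\le2^{dq'}n'/(3^{dq}n)\le1+\eta$. Hence
\[
e(n')\le(1+\eta)^{p/d}\big(e(n)+\eps_n\big)+\eps_{n'} .
\]
Letting $\eta\to0$, then $n'\to\infty$, then $n\to\infty$, we see that $e(n)$ has a finite limit $\beta_{p,d}$. The limit is positive, because a cell of unit volume costs at least as much as a ball of unit volume centered at its site.

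Finally, summing \eqref{eq:cauchy} along $n,2^dn,4^dn,\dots$ gives $|\tilde e(n)-\beta_{p,d}|\le Cn^{-\varsigma}$. This proves Theorems~\ref{thm:p} and~\ref{thm:2}.\hfill$\Box$

\section{Consequences}\label{sec:cons}

\subsection{Dimensions three and four}

The classical values $\zeta_3(1)=-8.9136\ldots$ and $\zeta_4(1)=-8\log2$ give, for some $\theta>0$,
\begin{align*}
\EE\,W_2^2(\mu_n,\nu)&=\beta_{2,3}\,n^{-2/3}-\frac{0.2257\ldots}{n}+O(n^{-1-\theta})&&\text{if }d=3,\\
\EE\,W_2^2(\mu_n,\nu)&=\beta_{2,4}\,n^{-1/2}-\frac{2\log2}{\pi^2\,n}+O(n^{-1-\theta})&&\text{if }d=4 .
\end{align*}
In both cases $e(n)$ eventually approaches its limit from below. In particular, the exponent $(d-2)/d$ of Theorem~\ref{thm:p} cannot be improved in general.

\subsection{Centering the central limit theorem}

For $d\ge5$, Feng \cite{Feng} proves that the variance of $W_2^2(\mu_n,\nu)$ has order $n^{-1-4/d}$, and that this cost is asymptotically standard Gaussian once it is centered at its mean and divided by its standard deviation. Since $n^{-1}=o(n^{-1/2-2/d})$ for $d\ge5$, Theorem~\ref{thm:2} allows the mean to be replaced by its leading term.

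\begin{corollary}
For $d\ge5$, the ratio
\[
\frac{W_2^2(\mu_n,\nu)-\beta_{2,d}\,n^{-2/d}}{\big(\operatorname{Var}W_2^2(\mu_n,\nu)\big)^{1/2}}
\]
converges in law to a standard Gaussian variable.
\end{corollary}

\section{Conclusion}

The Hessian of the semi-discrete cost with respect to the positions of the points controls the way in which a random sample feels the size of the torus. The bound on the trace norm of its distant blocks gives the rate $n^{-(d-2)/d}$ for every $p>1$, up to a factor $n^\eps$. For $p=2$ these blocks are close to the Hessian of the Green function, and this gives the exact second term in every dimension $d\ge3$.

Part of the prediction of \cite{CLPS} is not reached here. For $p\ne2$ we prove only an upper bound on the size of the correction, and identifying its coefficient would require a homogenization theory for the operator $\sA$. The exponent $p=1$ is excluded, because \eqref{eq:mono} fails. The two-sample problem is not covered either, since the Hessian of its cost is a singular measure.

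\end{document}
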